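# Self-avoiding walk in four dimensions: logarithmic corrections and the Brownian limit at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the four-dimensional weakly self-avoiding walk has partition function asymptotic to $A\mu^n(\log n)^{1/4}$, has mean-square displacement asymptotic to a multiple of $n(\log n)^{1/4}$, and converges to Brownian motion. The same holds for the sufficiently spread-out strictly self-avoiding walk and for self-repellent Brownian motion. We also obtain the asymptotics of the critical two-point function and of the number of polygons. The proof is a renormalisation in the memory of the walk. It uses neither supersymmetry nor the lace expansion.

## 1. Results

We consider four models. Each is a process $S$ started at $0$, with a weight on its path up to time $n$.

* **(A) Weakly self-avoiding walk (Domb–Joyce model).** $S$ is simple random walk on $\mathbb Z^4$. The weight is $\prod_{1\le s<t\le n}(1-\lambda 1\{S_s=S_t\})$.
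* **(B) Spread-out strictly self-avoiding walk.** The steps are uniform on $\{x\in\mathbb Z^4:0<\|x\|_\infty\le W\}$. The weight is that of (A) with $\lambda=1$.
* **(C) Self-repellent Brownian motion** [5, 15]. $S$ is Brownian motion in $\mathbb R^4$. The weight is $\exp(-\lambda\sum_{1\le s<t\le n}\int_0^1\mathsf v(|S_{t-r}-S_{s-r}|)\,dr)$, where $\mathsf v\ge0$ is continuous, compactly supported and nonzero.
* **(D) Continuous-time weakly self-avoiding walk** [2]. $S$ is simple random walk on $\mathbb Z^4$ with jump rate $8$. The weight is $\exp(-\lambda\int_0^n\!\int_0^n1\{S_s=S_t\}\,ds\,dt)$.

Let $c_n$ be the expected weight and $\mathbb P_n$ the normalised weighted law. Let $p_n(x)=\mathbb P_n(S_n=x)$, interpreted as a density in (C).

**Theorem.** *Let $\lambda>0$ be small enough or, in (B), let $W$ be large enough. Put $\delta=1/2000$. There are $\mu,A,D_*>0$ such that the following hold, with $\tau_n=D_*n(\log n)^{1/4}$.*

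**(a)** $c_n=A\mu^n(\log n)^{1/4}\,(1+O((\log n)^{-\delta}))$.

**(b)** $\mathbb E_n|S_n|^2=4D_*n(\log n)^{1/4}\,(1+O((\log n)^{-\delta}))$.

**(c)** *Under $\mathbb P_n$, the process $(S_{\lfloor nt\rfloor}/\sqrt{\tau_n})_{0\le t\le1}$ converges in law to standard Brownian motion. All moments of $S_n/\sqrt{\tau_n}$ converge.*

*In (D), $n$ may be real. In (A)–(C) we also have:*

**(d)** $\displaystyle\sum_{n\ge1}\mu^{-n}c_np_n(x)\sim\frac{A}{2\pi^2D_*}\,|x|^{-2}$ *as $|x|\to\infty$.*

**(e)** $c_np_n(0)\sim(2\pi D_*)^{-2}\mu^nn^{-2}(\log n)^{-1/2}$. *In (A), $n$ is even and the right side is doubled.*

In (A) and (B) the first step is free, and $(S_t-S_1)_{1\le t\le n}$ is the usual $(n-1)$-step walk. Statements (a)–(d) hold for that walk too. In (B), statements (a) and (e) count self-avoiding walks and rooted self-avoiding polygons.

### Previous work

For $d\ge5$, mean-field behaviour was proved by Brydges and Spencer [7] and by Hara and Slade [12]; see [11] for a recent alternative approach. For model (C) in $d\ge5$, Bolthausen, König and Mukherjee [5] bounded the critical two-point function, and Liu [15] found its asymptotics by Gaussian deconvolution. These arguments require $d>4$.

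The strongest previous results on $\mathbb Z^4$ concern Laplace transforms in time for model (D). Bauerschmidt, Brydges and Slade used a supersymmetric renormalisation group to prove the logarithmic correction for the susceptibility [2] and $|x|^{-2}$ decay at criticality [3]. Correlation lengths of finite order were treated in [4]. The result of [2] gives (a) after Cesàro averaging. **Statements (a)–(c) are posed as conjectures in [2, Section 1.3].** Brydges and Imbrie [6] proved the end-to-end law on a hierarchical lattice.

To my knowledge, (a)–(c) and (e) were not known for any of the four models, and (d) was not known for (A)–(C). I also know of no earlier proof of critical exponents for a finite-range strictly self-avoiding walk on $\mathbb Z^4$.

The critical density of the Bose gas model of [5] is $\sum_n\mu^{-n}c_np_n(0)$. By (e) it is finite. Thus the condensation transition conjectured in [5] occurs in $d=4$ at weak coupling.

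The proof needs a small parameter. It does not cover the nearest-neighbour strictly self-avoiding walk, whose best known displacement upper bounds are sub-ballistic ones [1, 10].

### Method

We switch on the interaction one dyadic time scale at a time and follow three numbers: the probability $\theta$ that two walks can be joined, the diffusion constant $D$, and the excluded volume $v$ of two independent walks. The effective coupling is $g=v/(2\pi D)^2$.

Multiplying the memory by $L$ changes the law of a walk of comparable length by $O(gL)$ in total variation. We take $L$ to be a small power of $1/g$. Then $gL$ is small, while the walk with the shorter memory consists of many almost independent blocks. This lets us compute the change of $(\theta,D,v)$ with an error $g^{1+\delta}$, which is summable over scales.

Induction on memory goes back to [7]. Renormalisation along the chain, with the second virial coefficient as coupling, comes from polymer physics [8, 9]. Treating four-dimensional intersections as rare events at each scale follows Lawler [13, 14]. No result of these works is used below.

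## 2. The inductive statement

### 2.1 A common framework

Cut the path into i.i.d. *legs* $\xi_1,\xi_2,\dots$ of unit duration. A leg has a displacement $X(\xi)$ and a radius $\rho(\xi)\ge|X(\xi)|$. The weight has the form
$$\prod_{1\le s<t\le n}(1-u_{st}),\qquad u_{st}=u(\xi_s,\xi_t;S_t-S_s)\in[0,1].$$
For two sequences of legs put $u_{st}(x)=u(\xi_s,\xi'_t;x+S'_t-S_s)$.

Let $\Gamma$ be $\mathbb R^4$ or a lattice. Let $dx$ be Lebesgue measure, or counting measure times the covolume. Let $\mathbb B$ be the Brillouin zone of $\Gamma$, which is $\mathbb R^4$ in the first case. We use the following properties, with $C_0$ fixed and $\beta$ small.

* **(M1)** The model is invariant under signed permutations of coordinates. Also $Ee^{\rho/C_0}\le C_0$, and $u(\xi,\xi';x)=0$ if $|x|>\rho(\xi)+\rho(\xi')$.
* **(M2)** $S_2\in\Gamma$ has density at most $C_0$. The set $\mathbb B$ contains the unit ball, and $|Ee^{iq\cdot S_2}|\le e^{-(|q|^2\wedge1)/C_0}$ on $\mathbb B$.
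* **(M3)** $\int_\Gamma u(\xi,\xi';x+y)\,dx$ is at most $\beta$ for every $y$, and at least $\beta/2$ for $y=0$.
* **(M4)** $Eu_{st}\le C_0\beta$. For independent sequences and $(s,t)\ne(s',t')$, $E\int_\Gamma u_{st}(x)u_{s't'}(x)\,dx\le C_0\beta^2$.

In (A), take the even sublattice and $\beta=2\lambda$. In (B), divide space by $W$ and take $\Gamma=W^{-1}\mathbb Z^4$, $\beta=W^{-4}$. In (C), take $\Gamma=\mathbb R^4$ and $\beta=\lambda\int\mathsf v(|x|)dx$. In (D), take $\Gamma=\mathbb Z^4$ and $\beta=2\lambda$, and absorb the self-interaction of a leg into its law; this changes $c_n$ by an exact exponential factor. Properties (M1)–(M3) are then elementary. Property (M4) holds in (B) because a step has point probabilities at most $\beta$. In the other models it holds because $u\le C_0\beta$.

Given the legs, declare each pair $(s,t)$ a *contact*, independently with probability $u_{st}$. Then
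$$U(\mathcal A)=1-\prod_{(s,t)\in\mathcal A}(1-u_{st})$$
is the conditional probability that $\mathcal A$ contains a contact.

For an integer interval $I=(s,t]$ put $X_I=S_t-S_s$ and $\rho_I=\max_{r\in I}(|S_r-S_s|+\rho(\xi_r))$. For intervals with even left endpoints define the *excluded volume*
$$V(I,I')=\int_\Gamma U_{I\times I'}(x)\,dx,\qquad U_{I\times I'}(x)=1-\prod_{s\in I,\,t\in I'}(1-u_{st}(x)).$$
It depends only on the legs in $I$ and $I'$. It is increasing and subadditive in each argument, and at most $\beta|I||I'|$.

We write $\|\nu-\nu'\|=\sup_{0\le f\le1}|\nu f-\nu'f|$ and $\varphi_t(x)=(2\pi t)^{-2}e^{-|x|^2/2t}$.

### 2.2 Scales

Fix $p=10^5$ and $K=2^{25}$. Scale $j\ge1$ has *memory* $\sigma_j=2^j$ and *block length* $\ell_j=K\sigma_j$. Scale $0$ has $\sigma_0=0$ and $\ell_0=2$. We omit the index when the scale is fixed.

A *chain* of length $n$ consists of $n$ legs, weighted only by the factors with $t-s\le\sigma$. Its partition function is $Z^n$ and its law is $P^n$. Its *head* and *tail* are its first and last $\sigma$ legs. Joining two chains produces an extra weight $w\in[0,1]$, which depends only on the tail of the first and the head of the second.

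We divide a chain of length $n\ge\ell$ into *blocks* $B_1,B_2,\dots$ of length $\ell$, except that the last has length in $[\ell,2\ell)$. A block is *interior* if it is neither first nor last. With $M(n)=E^n|S_n|^2/4$, define
$$\theta=\frac{Z^{2\ell}}{(Z^\ell)^2},\qquad D=\frac{M(4\ell)-M(3\ell)}{\ell},$$
$$v=\frac{(E^{3\ell}\otimes E^{3\ell})\,V(B_2,B_2')}{\ell^2},\qquad v^+=\frac{(E^{4\ell}\otimes E^{4\ell})\,V(B_2\cup B_3,B_2'\cup B_3')}{4\ell^2},$$
$$g=\frac v{(2\pi D)^2},\qquad h=\frac\beta{D^2},\qquad R^2=D\ell,\qquad\varepsilon=g^{100}.$$

The hypotheses at a scale are as follows.

* **(H0)** $0<g\le2g_0$, $D\ge D_0/2$, $h\le g^{1/3}$ and $\theta\ge g^{1/3}$.
* **(H1)** If $n\ge\ell$, and $f,f'\in[0,1]$ are functions of the head and the tail respectively, then $|E^n[ff']-E^\ell f\,E^\ell f'|\le\varepsilon^4$.
* **(H2)** For independent chains of lengths $n,n'\in[\ell,4\ell]$, we have $\|\rho_{(0,n]}\|_p\le C_1R$ and $\|V((0,n],(0,n'])\|_p\le C_1v\ell^2$. Every block $B$ of these chains has $E|X_B|^2\le9R^2$.
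* **(H3)** In a chain of length $n\in[3\ell,4\ell]$, let $\kappa$ be the law of $X_{B_2}$ given the legs outside $B_2$. Except with probability $\varepsilon^2$, $\kappa$ is within $\varepsilon^2$ of a law with density at most $C_1R^{-4}$, and $|\hat\kappa(q)|\le e^{-(R^2|q|^2\wedge1)/C_1}$ on $\mathbb B$.
* **(H4)** $E^nU(\{t-s>\sigma\})\le C_1g$ for $n\in[\ell,4\ell]$.
* **(H5)** $v-v^+\le C_1gv$.

Here $C_1$ is a large constant depending only on $C_0,K,p$. Implicit constants may depend on $C_0,C_1,K,p$, and $\beta$ is chosen small after these are fixed.

At scale $0$ the legs are independent, $\theta_0=1$, $D_0\asymp1$ and $g_0\asymp\beta$. So (M1)–(M4) give (H0)–(H5) there.

**Proposition.** *Suppose (H0)–(H5) hold at scale $i$, and $L=\sigma_j/\ell_i$ lies in $[g_i^{-1/100},g_i^{-3/100}]$. Then (H1)–(H5) hold at scale $j$,*
$$\theta_j/\theta_i,\quad D_j/D_i,\quad v_j/v_i\ =\ 1+O(1/L),\tag{1}$$
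*and, each with an error $O(g_j^{1+\delta})$,*
$$\frac{\theta_{j+1}}{\theta_j}=1-g_j\log2,\qquad\frac{D_{j+1}}{D_j}=1+g_j\log2,\qquad\frac{v_{j+1}}{v_j}=1-2g_j\log2.\tag{2}$$

## 3. Consequences of the hypotheses

Fix a scale satisfying (H0)–(H5). In this section chains have at most $1/g$ blocks. Note that $g\le h$ and $\beta\le v/g$. Lemmas 1 and 2 use only (H1), (H2), $\theta\ge g$ and $\beta\le v/g$.

**Lemma 1 (decoupling).** *For $n,n'\ge\ell$,*
$$Z^{n+n'}/(Z^nZ^{n'})=\theta+O(\varepsilon^4).\tag{3}$$
*Let $I_1,\dots,I_k$ be disjoint, non-adjacent intervals of a chain. Suppose that they, and all components ("gaps") of their complement, have length at least $\ell$. Let $\nu$ be the joint law of their legs. Let $\nu_r$ be the law of the legs of $I_r$ in the shorter chain made of $I_r$ and a margin of $\ell$ legs on each side where $I_r$ meets a gap. Put $\bar\nu_r=(\nu_r+\varepsilon P^{|I_r|})/(1+\varepsilon)$. Then*
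$$\nu\le(1+\varepsilon)^{2k}\bigotimes_r\bar\nu_r\le2\bigotimes_r\bar\nu_r,\qquad\Big\|\nu-\bigotimes_r\nu_r\Big\|\lesssim k\varepsilon.$$
*If $k=1$, then also $\nu\le8\theta^{-2}P^{|I_1|}$.*

*Proof.* The ratio in (3) is $(E^n\otimes E^{n'})w$. Apply (H1) to each factor.

Integrate out the gaps. The density of $\nu$ with respect to $\bigotimes P^{|I_r|}$ is proportional to a product of one factor $E^{\rm gap}[ww']$ per gap. Here $w,w'$ are the junction weights at its ends; one is absent for a gap at an end of the chain. Put $y=E^\ell w$ and $y'=E^\ell w'$, which are functions of the neighbouring intervals. By (H1), the factor lies between $(y-\varepsilon^2)_+(y'-\varepsilon^2)_+$ and $(y+\varepsilon^2)(y'+\varepsilon^2)$.

Let $Y_r$ be the product of the at most two functions $y$ attached to $I_r$. Then $\nu_r$ has density $Y_r/m_r$, and $m_r\ge\theta^2/4$ by (3). The density of $\nu$ is therefore at most
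$$\prod_r\frac{Y_r+3\varepsilon^2}{m_r-3\varepsilon^2}\le\prod_r(1+\varepsilon)\Big(\frac{Y_r}{m_r}+\varepsilon\Big).$$
This gives both domination claims. The total variation bound follows because $\nu$ has mass one. ∎

In particular, $\|\rho_B\|_p\lesssim R$ for every block. If $B,B'$ lie in independent chains, or are non-adjacent blocks of one chain, then $\|V(B,B')\|_p\lesssim v\ell^2$. If both are also interior, then $EV(B,B')=v\ell^2(1+O(g^{99}))$.

**Lemma 2 (sums of blocks).** *Let $J$ consist of $k$ consecutive blocks.*

1. $\|\rho_J\|_p\le(C_p+O(k^{-1/4}))R\sqrt k$, *where $C_p$ depends only on $p$.*
2. $E|X_J|^2=4D|J|+O(R^2)$. *Also $M(n+\ell)-M(n)=D\ell(1+O(g^{10}))$ for multiples $n\ge3\ell$ of $\ell$.*
3. $|Ee^{iq\cdot X_J}-e^{-D|J||q|^2/2}|\lesssim k^{-1/4}(1+kR^2|q|^2)^2$ *for $q\in\mathbb R^4$.*
4. *If $J'$ consists of $k'$ consecutive blocks of an independent chain, then*
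$$\Big\|\sum_{B\subset J,\,B'\subset J'}V(B,B')-v|J||J'|\Big\|_p\lesssim(k+k')^{3/2}v\ell^2.$$

*Proof.* (1) Treat even and odd blocks separately. Under the dominating product measure their displacements are independent and symmetric. The inequalities of Rosenthal and Doob bound the maximal partial sum in $L^p$ by $C_pR\sqrt k+O(k^{1/p}R)$. The largest block radius contributes $O(k^{1/p}R)$.

(2) Use Lemma 1 and Cauchy–Schwarz. Up to $O(\sqrt\varepsilon R^2)$, the covariance $EX_{B_a}\cdot X_{B_b}$ vanishes for $|a-b|\ge2$. To the same accuracy, it equals a constant $m_{|a-b|}$ when both blocks are interior and $|a-b|\le1$. The terms involving an end block are $O(R^2)$, and to the same accuracy they are equal for all multiples $n\ge3\ell$ of $\ell$. The definition of $D$ gives $m_0+2m_1=4D\ell+O(\sqrt\varepsilon R^2)$. Sum the covariances.

(3) We may assume that $k$ is large. Delete every $\lceil\sqrt k\rceil$-th block. The deleted displacement has $L^2$ norm $O(k^{1/4}R)$. The $O(\sqrt k)$ remaining groups are independent up to $O(k\varepsilon)$. By symmetry and parts (1) and (2), a group $G$ has characteristic function $e^{-D|G||q|^2/2}+O(R^2|q|^2+kR^4|q|^4)$. Multiply these.

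(4) The $O(k+k')$ terms involving end blocks contribute $O((k+k')v\ell^2)$. Group the other pairs $(B_a,B'_b)$ by the value of $b-a$ and the parity of $a$. Within a group the terms are independent under the dominating measure, with mean $v\ell^2(1+O(g^{99}))$. Apply Rosenthal's inequality to each of the $O(k+k')$ groups. ∎

**Lemma 3 (local limit theorem).** *Let $J$ consist of $k\ge1$ consecutive interior blocks, and let $\eta$ denote the legs outside $J$. There is a kernel $0\le\pi(x|\eta)\lesssim(kR^2)^{-2}$ such that, whenever $0\le f(\eta,x)\le H(\eta)$,*
$$Ef(\eta,X_J)=E\int_\Gamma f(\eta,x)\pi(x|\eta)\,dx+O(g^{10}\|H\|_2).$$
*If $k\ge g^{-1/200}$, we may take $\pi(x|\eta)=\varphi_{kR^2}(x)+O(k^{-1/10}(kR^2)^{-2})$.*

*Proof.* Condition on all legs except those of the first, third, fifth, … blocks of $J$. These $m=\lceil k/2\rceil$ blocks then have independent displacements, with laws $\kappa_1,\dots,\kappa_m$. Apply the last claim of Lemma 1 to each such block together with its neighbours. It shows that all $\kappa_r$ have the properties in (H3), except with probability $O(k\theta^{-2}\varepsilon^2)$.

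On the exceptional event, replace the $\kappa_r$ by a fixed law with those properties. Then replace $\kappa_1$, and $\kappa_2$ if present, by the nearby laws of bounded density. This gives a variable $\tilde X$ with $P(\tilde X\ne X_J)\lesssim\varepsilon$. Let $\pi$ and $\psi$ be its density and characteristic function given $\eta$.

If $m\le2$, the bound on $\pi$ is immediate. Otherwise Plancherel's identity gives $\int_{\mathbb B}|\hat\kappa_1\hat\kappa_2|\lesssim R^{-4}$, and the remaining factors have product at most $e^{-(m-2)(R^2|q|^2\wedge1)/C_1}$. Hence $\int_{\mathbb B}|\psi|\lesssim(kR^2)^{-2}$, and the region $|q|R\sqrt k>k^{1/100}$ contributes $O(k^{-10}R^{-4})$. Fourier inversion bounds $\pi$, and Cauchy–Schwarz gives the displayed identity.

Now let $k\ge g^{-1/200}$, and let $J^\circ$ be $J$ without its two end blocks. By Lemma 1 and Markov's inequality, the following hold outside a set of $\eta$ of probability $O(g^{20})$:

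* $P(\tilde X\ne X_J\mid\eta)\le g^{20}$;
* the conditional law of $X_{J^\circ}$ is within $g^{20}$ of its unconditional law;
* $E[|X_J-X_{J^\circ}|\mid\eta]\le k^{1/4}R$ (here use the $p$-th moment).

For such $\eta$ and $|q|R\sqrt k\le k^{1/100}$, Lemma 2(3) gives $|\psi(q)-e^{-kR^2|q|^2/2}|\lesssim k^{-0.21}$. This region has volume $O(k^{0.04}(kR^2)^{-2})$, so Fourier inversion gives the claim. For the exceptional $\eta$, put $\pi=\varphi_{kR^2}$. ∎

We refer to an application of Lemma 3 as *integrating out $J$*. Its additive error is negligible in the next two lemmas, because $\beta\le v/g$ and chains have at most $1/g$ blocks.

For one chain and $a\le b$, put
$$U_{ab}=U(\{s\in B_a,\ t\in B_b,\ t-s>\sigma\}).$$
For two independent chains, each with at least four blocks, a *square* $\alpha=(a,b)$ is a pair of interior blocks $B_a,B_b'$. Write
$$U_\alpha(x)=U_{B_a\times B_b'}(x),\qquad V_\alpha=V(B_a,B_b'),\qquad\langle F\rangle=E\int_\Gamma F(x)\,dx,\qquad\omega=gv\ell^2.$$
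For distinct squares $\alpha=(a,b)$ and $\alpha'=(a',b')$, put $k_1=|a-a'|$, $k_2=|b-b'|$ and $k=k_1+k_2$.

**Lemma 4 (two chains).** *The following hold, also with the roles of the chains exchanged.*

1. $\langle U_\alpha U_{\alpha'}\rangle\lesssim\omega k^{-2}$. *If $m=k_1\wedge k_2\ge2g^{-1/200}$, then $\langle U_\alpha U_{\alpha'}\rangle=\omega k^{-2}(1+O(m^{-1/10}))$.*
2. *If $k_2\ge2$ and $H\in[0,1]$ is a function of the first chain, then $\langle U_\alpha U_{\alpha'}H\rangle\lesssim\omega(\sqrt{EH}+g)$.*
3. *If $k_1\ge3$ and $\alpha''$ is a third square, then $\langle U_\alpha U_{\alpha'}U_{\alpha''}\rangle\lesssim h\omega$.*
4. *If $U_{cd}$ refers to the first chain and $d-c\ge k_1+3$, then $\langle U_\alpha U_{\alpha'}U_{cd}\rangle\lesssim h\omega$.*

*Proof.* (1) If $k_1,k_2\le1$, both squares lie in a $2\times2$ array of squares. The product $U_\alpha U_{\alpha'}$ is at most the sum of the four $U$'s minus the $U$ of their union. By Lemma 1 and (H5), $\langle U_\alpha U_{\alpha'}\rangle\le4\ell^2(v-v^+)+O(\varepsilon\beta\ell^2)\lesssim\omega$.

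Otherwise we may suppose $k_1\ge k_2\vee2$. Let $J$ consist of the blocks strictly between $a$ and $a'$. Then $\int U_\alpha U_{\alpha'}\,dx=f(\eta,X_J)$, where $\eta$ includes the second chain and
$$\int_\Gamma f(\eta,y)\,dy=V_\alpha V_{\alpha'}.\tag{4}$$
Integrating out $J$ gives the bound $C(kR^2)^{-2}(v\ell^2)^2\lesssim\omega k^{-2}$.

For the asymptotics, let $J'$ consist of the blocks strictly between $b$ and $b'$, except the two outermost. On the support of $f$ we have $y=\pm X'_{J'}+O(\rho_*)$, where $\rho_*$ is a sum of six block radii. With $t=(k_1-1)R^2$, Lemma 3 and Hölder's inequality give
$$\langle U_\alpha U_{\alpha'}\rangle=E[V_\alpha V_{\alpha'}\varphi_t(X'_{J'})]+O(\omega k^{-2.1}).$$
By Lemma 1 the three factors are independent up to $O(\varepsilon)$. Lemma 2(3) and Fourier inversion give $E\varphi_t(X'_{J'})=(2\pi kR^2)^{-2}(1+O(m^{-1/4}))$. Finally, $(v\ell^2)^2/(2\pi R^2)^2=\omega$.

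(2) Integrate out the blocks between $b$ and $b'$. By (4) this gives $CR^{-4}E[V_\alpha V_{\alpha'}H]$. Apply Hölder's inequality.

(3) Choose $e\ne a''$ strictly between $a$ and $a'$. One of $a,a',a''$ is alone on its side of $e$. After translating $x$ if necessary, only the corresponding square depends on $X_{B_e}$. Integrating out $B_e$ replaces its factor by at most $CR^{-4}\beta\ell^2=Ch$. Apply (1) to the other two squares.

(4) Some block strictly between $c$ and $d$ lies outside the closed interval with endpoints $a,a'$. Integrating it out replaces $U_{cd}$ by at most $Ch$. Apply (1). ∎

**Lemma 5 (one chain of length $n$).** *Put $k=b-a$.*

1. $EU_{ab}\lesssim g(1+k)^{-2}$.
2. *If $k\ge10$, the blocks $a-1$ and $b+1$ are interior, and $(a',b')\ne(a,b)$, then $E[U_{ab}U_{a'b'}]\lesssim gh$.*
3. *If the blocks $a,b$ are interior and $k\ge2g^{-1/200}$, then*
$$EU_{ab}=\frac g{k^2}(1+O(k^{-1/10})),\qquad E[U_{ab}|S_n|^2]=\frac{4Dg}{k^2}\big(n-k\ell+O(nk^{-1/10})\big).$$

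*Proof.* (1) For $k\le1$, use (H4) and Lemma 1. Otherwise let $J$ consist of the blocks strictly between $a$ and $b$. The integral of $U_{ab}$ over $X_J$ is $V(B_a,B_b)$. Integrate out $J$.

(2) Suppose $|a-a'|\ge2$ or $|b-b'|\ge2$. Then some $e\notin\{a,b,a',b'\}$ lies in exactly one of the open intervals $(a,b)$ and $(a',b')$. Integrating out $B_e$ replaces the corresponding factor by at most $Ch$. Bound the other factor by (1).

In the remaining case, choose interior two-block intervals containing $\{a,a'\}$ and $\{b,b'\}$. Integrate out everything between them. They are independent up to $O(\varepsilon)$, so the first case of Lemma 4(1) gives $CR^{-4}\omega\lesssim g^2$.

(3) Let $\rho_*$ be the sum of the radii of blocks $a-1,a,b,b+1$. If $U_{ab}>0$, then $|X_J|\lesssim\rho_*$. For $H=H(\eta)\ge0$, Lemma 3 gives
$$E[U_{ab}H]=\frac{E\big[H\,V(B_a,B_b)\big(1+O(k^{-1/10}+\rho_*^2/(kR^2))\big)\big]}{(2\pi kR^2)^2}+O(g^{10}\|H\|_2).$$
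The choice $H=1$ gives the first formula.

Let $S^\circ$ be the total displacement of the blocks outside $[a-1,b+1]$. If $U_{ab}>0$, then $|S_n|^2=|S^\circ|^2+O(\rho_*|S^\circ|+\rho_*^2)$. The variable $S^\circ$ is independent of $V(B_a,B_b)$ up to $O(\varepsilon)$, and $E|S^\circ|^2=4D(n-k\ell)+O(R^2)$. Apply the display with $H=|S^\circ|^2$ and with $H=\rho_*|S^\circ|+\rho_*^2$, and use Hölder's inequality. ∎

## 4. Proof of the Proposition

Quantities without a scale index refer to scale $i$. Put $N=\ell_j/\ell=KL$. The assumptions give
$$g\le L^{-33},\qquad h\le L^{-11},\qquad g^{-1/p}\le L^{1/1000},\qquad L^{-1/20}\le g^\delta.$$

For a chain of length $n\in[\ell,8\ell_j]$ let $\Upsilon=U(\{\sigma<t-s\le\sigma_j\})$ and $z=1-E\Upsilon$. By Lemma 5(1),
$$E\Upsilon\lesssim gL,\qquad Z_j^n=zZ^n,\qquad\frac{dP_j^n}{dP^n}=\frac{1-\Upsilon}z.\tag{5}$$
This density is at most $1+O(gL)$. It differs from $1$ by $O(gL)$ in mean and by $O(L^{-16})$ in the norm $\|\cdot\|_2$.

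### Step 1. Estimate (1), and hypotheses (H2) and (H4)

The claim for $\theta_j$ follows from (3) and (5). The claim for $D_j$ follows from (5) and Lemma 2(1, 2). For intervals $I,I'$ made of interior blocks, inclusion–exclusion gives
$$0\le\sum_\alpha V_\alpha-V(I,I')\le\sum_{\alpha\ne\alpha'}\int U_\alpha U_{\alpha'}\,dx,\tag{6}$$
with sums over the squares of $I\times I'$. The right side has mean $O(N^4\omega)$. So Lemma 2(4) and (5) give the claim for $v_j$.

By Lemma 2, subadditivity of $V$, and (5), the three quantities in (H2) at scale $j$ are at most $3C_pR_j$, $17v_j\ell_j^2$ and $9R_j^2$.

For (H4), sum Lemma 5(3) over interior pairs with $b-a\ge L-1$, and use Lemma 5(1) for pairs involving an end block. This gives the bound $5Kg_j$. None of these final constants depends on $C_1$.

### Step 2. Hypothesis (H1)

In this step heads, tails and junction weights refer to memory $\sigma_j$. Let $m=4\sigma_j$. Let $\mu_n$ be the joint law of the head and tail under $P_j^n$, and let $\mu^{\rm h},\mu^{\rm t}$ be the marginals of $\mu_m$. Lemma 1 and (5) give, with $e=O(gL)$,
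$$\|\mu_n-\mu^{\rm h}\otimes\mu^{\rm t}\|\le e\quad(m\le n\le2m),\qquad(\mu^{\rm t}\otimes\mu^{\rm h})w=\frac{Z_j^{2m}}{(Z_j^m)^2}\ge\frac\theta2.$$

For a tail law $\nu$, let $w_\nu$ be the function of the head obtained by integrating $w$ against $\nu$. Appending $m$ legs changes $\nu$ into the tail law $\Phi\nu(f)=\mu_m(w_\nu f)/\mu_m(w_\nu)$. We have
$$\Phi\nu(f)-\mu^{\rm t}f=\frac{(\mu_m-\mu^{\rm h}\otimes\mu^{\rm t})\big(w_\nu\,(f-\mu^{\rm t}f)\big)}{\mu_m(w_\nu)}.$$
On the ball $\mathcal B=\{\|\nu-\mu^{\rm t}\|\le\theta/8\}$ the denominator is at least $\theta/4$. So on $\mathcal B$ we have $\|\Phi\nu-\mu^{\rm t}\|\lesssim e/\theta$, and $\Phi$ has Lipschitz constant $O(e/\theta^2)$. By (H0), $e/\theta^2\lesssim g^{0.3}$. Thus $\Phi$ maps $\mathcal B$ to itself and contracts distances by a factor $g^{1/4}$. The set $\Phi^{K/4-1}\mathcal B$ therefore has diameter $d\le\varepsilon_j^5$.

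Write $n\ge\ell_j$ as $n_0+rm$, with $m\le n_0<2m$ and $r\ge K/4-1$. Tilt $P_j^n$ by $1+f$, where $f\in[0,1]$ is a function of the head. The resulting tail law is $\Phi^r\nu_0$, where $\|\nu_0-\mu^{\rm t}\|\lesssim e$. Hence all these tail laws, for all $n$ and $f$, are within $d$ of one another.

Subtracting the case $f=0$ gives $|E_j^n[ff']-E_j^nf\,E_j^{\ell_j}f'|\le3d$. The same argument read from right to left gives $|E_j^nf-E_j^{\ell_j}f|\le d$. This proves (H1).

### Step 3. Hypothesis (H3)

Inside the second scale-$j$ block take the intervals
$$J_r=\big(\ell_j+(4r-3)\sigma_j,\ \ell_j+(4r-2)\sigma_j\big],\qquad1\le r\le K/4.$$
Under $P_j^n$, given all other legs, the $X_{J_r}$ are independent. The law $\kappa_r$ of $X_{J_r}$ depends only on the $\sigma_j$ legs on each side of $J_r$. Put $t=D\sigma_j$, and let $\chi$ be the probability measure on $\Gamma$ proportional to $\varphi_t\,dx$. Put $d_r=\|\kappa_r-\chi\|$, with $d_r=1$ where $\kappa_r$ is undefined.

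Integrate the estimate of Lemma 3 over $|x|\le L^{1/100}\sqrt t$. It shows that the joint law of the legs outside $J_r$ and of $X_{J_r}$ is within $O(L^{-1/20})$ of a product law with second factor $\chi$. By (5) this holds under $P_j^n$ too. So $E_jd_r$ and $Ed_r$ are $O(L^{-1/20})$.

Apply the domination in Lemma 1 to the intervals $J_r$, enlarged by $\sigma_j$ on each side. It gives
$$E_j\prod_rd_r\lesssim L^{-K/80}\le\varepsilon_j^6.$$
Except with probability $\varepsilon_j^2$, the conditional mean of $\prod d_r$ given the legs outside the block is therefore at most $\varepsilon_j^3$. Fix such outside legs. The law $\kappa$ in (H3) is a mixture of translates of $\kappa_1*\dots*\kappa_{K/4}$.

Write $\kappa_r=\kappa_r\wedge\chi+(\kappa_r-\chi)_+$. The convolution is then the sum of a measure of density at most $Kt^{-2}$ and a measure of mass $\prod d_r$. This gives the density claim.

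With conditional probability at least $1/2$, some $d_r\le1/8$. For $q\in\mathbb B$ with $t|q|^2\ge4$, Poisson summation gives $|\hat\chi(q)|\le1/4$, so $|\hat\kappa_r(q)|\le1/2$. For smaller $q$, use the inequality
$$1-|\hat\kappa_r(q)|^2\ge l^{-2}\big(1-|\hat\kappa_r(lq)|^2\big),\qquad l=\lceil2/(|q|\sqrt t)\rceil.$$
Thus $|\hat\kappa(q)|\le1-c(t|q|^2\wedge1)$ on $\mathbb B$, with $c$ absolute. Since $t=(1+o(1))R_j^2/K$, (H3) holds with a constant depending only on $K$.

By (1), (H1) and (H2), Lemmas 1 and 2 are now available at scale $j$.

### Step 4. The flow of $\theta$ and $D$

Let $n\le8\ell_j$ be a positive multiple of $\ell_j$. Put
$$\Xi=(1-\Upsilon)\,U(\{\sigma_j<t-s\le2\sigma_j\}),\qquad T=\sum_{L\le b-a\le2L}U_{ab}.$$
The density of $P_{j+1}^n$ with respect to $P^n$ is $(1-\Upsilon-\Xi)/(z-E\Xi)$.

Consider the event that exactly one pair of blocks contains a contact of range greater than $\sigma$. It gives the lower bound in
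$$\sum\nolimits^*U_{ab}\Big(1-\sum_{(a',b')\ne(a,b)}U_{a'b'}\Big)\le\Xi\le T.$$
Here $\sum^*$ is over $L<b-a<2L$ with blocks $a-1,b+1$ interior. Lemma 5(1, 2) gives
$$E(T-\Xi)\lesssim g/L+L^4gh\lesssim g/L.$$
Let $F=|S_n|^2/4$. Since $T\lesssim L^2$ and $\|F\|_{p/2}\lesssim Dn$, Hölder's inequality gives $E[F(T-\Xi)]\lesssim DngL^{-1/2}$.

There are $n/\ell-k$ pairs with $b-a=k$. Those involving an end block were already discarded in $\sum^*$. Hence Lemma 5(3), together with $M_j(n)=Dn(1+O(1/L))$, yields
$$E\Xi=g\sum_{k=L}^{2L}\frac{n/\ell-k}{k^2}+O(gL^{-1/10})=g\Big(\frac n{2\sigma_j}-\log2+O(L^{-1/10})\Big),\tag{7}$$
$$M_j(n)E\Xi-E[F\Xi]=gD\sum_{k=L}^{2L}\frac{n-k\ell}k+O(gDnL^{-1/10})=gD\big(n\log2-\sigma_j+O(nL^{-1/10})\big).\tag{8}$$

We have $Z_{j+1}^n/Z_j^n=1-E\Xi/z$. Use (7) with $n=4\ell_j$ and $n=2\ell_j$, and (3) at scale $j$. The terms proportional to $n$ cancel, leaving
$$\theta_{j+1}/\theta_j=1-g\log2+O(gL^{-1/10}).$$

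The left side of (8) equals $(z-E\Xi)(M_{j+1}(n)-M_j(n))$. Subtract the cases $n=8\ell_j$ and $n=6\ell_j$, and use Lemma 2(2) at scale $j$. This gives
$$D_{j+1}/D_j=1+g\log2+O(gL^{-1/10}).$$

### Step 5. The flow of $v$, and hypothesis (H5)

Take two independent chains of length $6\ell_j$, with middle thirds $I,I'$. Then $I\times I'$ consists of four quadrants, each of $N\times N$ squares. We first double the length of the intervals and then double the memory.

**Doubling the length.** Let $\Delta$ be the sum of the excluded volumes of the four quadrants, minus $V(I,I')$. By Lemma 1 at scale $j$,
$$E_j\Delta=4\ell_j^2\big(v_j-v_j^++O(g^{99}v)\big).$$

Call an unordered pair of squares a *cross pair* if they lie in different quadrants. Call it *generic* if also $k_1\wedge k_2\ge L^{3/4}$. The integrand of $\Delta$ is the conditional mean of $(Y-1)_+$, where $Y$ counts the quadrants containing a contact. Hence
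$$\sum_{\rm generic}\int U_\alpha U_{\alpha'}\Big(1-\sum_{\alpha''\ne\alpha,\alpha'}U_{\alpha''}\Big)dx\ \le\ \Delta\ \le\ \sum_{\rm cross}\int U_\alpha U_{\alpha'}\,dx.\tag{9}$$

Put $\psi(y)=(1-|y_1|)_+(1-|y_2|)_+$. The number of ordered cross pairs with difference $y\in\mathbb Z^2$ is $4N^2[\psi(y/2N)-\psi(y/N)]$, which is $O(N|y|_1)$. A Riemann sum and Frullani's integral give
$$\sum_{\rm cross}k^{-2}=2N^2\int_{\mathbb R^2}\frac{\psi(y/2)-\psi(y)}{|y|_1^2}\,dy+O(N\log N)=8N^2\log2+O(N\log N).$$
The non-generic pairs contribute $O(N^{7/4}\log N)$ to this sum. By Lemma 4(3), the triple terms in (9) have total mean $O(N^6h\omega)$. Lemma 4(1) now gives
$$E\Delta=8N^2\omega\log2\,(1+O(L^{-1/20})).$$

By (5), $|E_j\Delta-E\Delta|\lesssim gL\,E\Delta+E[\Delta(\Upsilon+\Upsilon')]$. Insert the upper bound in (9). Use Lemma 4(2) for generic pairs and $\Upsilon,\Upsilon'\le1$ for the others. The result is $O((N^4L^{-16}+N^{7/4}\log N)\omega)$. Since $N^2\omega=gv\ell_j^2$, we obtain
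$$v_j-v_j^+=2gv\log2\,(1+O(L^{-1/20})).\tag{10}$$
In particular, (H5) holds at scale $j$ with constant $2$.

**Doubling the memory.** Put $\bar V=V(I,I')-4\ell_j^2v$. The densities of $P_{j+1}^n$ and $P_j^n$ with respect to $P^n$ are at most $2$, and they differ by $O(\Xi+g)$. Therefore
$$4\ell_j^2|v_{j+1}-v_j^+|\lesssim E\big[|\bar V|(\Xi+\Xi'+g)\big]+g^{99}v\ell_j^2.$$
Bound $|\bar V|$ by $|\sum V_\alpha-4\ell_j^2v|$ plus the right side of (6). By Lemma 2(4), (7) and Hölder's inequality, the first term contributes
$$O(N^{3/2}v\ell^2g^{1-1/p})=O(N^{7/4}\omega).$$
The right side of (6), multiplied by $g$, contributes $O(gN^4\omega)$.

It remains, by symmetry, to bound $\sum_{\alpha\ne\alpha'}\langle U_\alpha U_{\alpha'}\Xi\rangle$. There are three cases.

* If $k_2\ge2$, use Lemma 4(2). The total is $O(N^4\sqrt g\,\omega)$.
* If $k_2\le1$ and $k_1<L/2$, use $\Xi\le T$ and Lemma 4(4). The total is $O(N^5h\omega)$.
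* If $k_2\le1$ and $k_1\ge L/2$, use $\Xi\le1$ and Lemma 4(1). The total is $O(N\omega)$.

Thus $|v_{j+1}-v_j^+|\lesssim gvL^{-1/4}$. Together with (10) and (1), this gives the last relation in (2). The Proposition is proved. ∎

## 5. Proof of (a)–(c)

### Closing the induction

Let $j_0$ be the least $j$ with $\sigma_j/2\ge g_0^{-1/100}$. We show by induction that (H0)–(H5) and (2) hold for every $j\ge j_0$.

If $\sigma_j/2\le g_0^{-3/100}$, apply the Proposition with $i=0$. Otherwise take the largest $i\in[j_0,j)$ with $\sigma_j/\ell_i\ge g_i^{-1/100}$. The index $j_0$ has this property and $j-1$ does not. By maximality, $\sigma_j/\ell_i<2g_{i+1}^{-1/100}\le g_i^{-3/100}$. So the Proposition applies, and only (H0) remains to be checked.

For all scales treated so far, (2) gives
$$g_{j+1}=g_j\big(1-4g_j\log2+O(g_j^{1+\delta})\big).$$
Hence $g_j$ decreases, and $\sum_{k\ge j}g_k^{1+\delta}\lesssim g_j^\delta$ over those scales. Both $D_jg_j^{1/4}$ and $\theta_jg_j^{-1/4}$ change by a factor $1+O(g_j^{1+\delta})$ at each step. Starting from (1) at $j_0$, we get
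$$D_j=D_0(g_0/g_j)^{1/4}(1+O(\beta^\delta)),\qquad\theta_j=(g_j/g_0)^{1/4}(1+O(\beta^\delta)).$$
In particular $h_j\asymp(\beta g_j)^{1/2}$. This proves (H0) and closes the induction.

From now on constants may depend on $\beta$. The recursion gives $1/g_j=4j\log2+O(j^{1-\delta})$. The two products above converge, with error $O(j^{-\delta})$. So there are $A,D_*>0$ with
$$\theta_j^{-1}=A(j\log2)^{1/4}(1+O(j^{-\delta})),\qquad D_j=D_*(j\log2)^{1/4}(1+O(j^{-\delta})).\tag{11}$$

As $\beta\to0$ we have $A\sim(4g_0)^{1/4}$. For model (D) this is $(\lambda/2\pi^2)^{1/4}$, which agrees with the amplitude found in [2, Theorem 1.1].

### Walks of fixed length

Let $\Lambda=\log n$. Choose $i$ so that $L:=n/\ell_i\in[\Lambda^{1/50},2\Lambda^{1/50})$. Then $g=g_i\asymp1/\Lambda$ and $i\log2=\Lambda+O(\log\Lambda)$. Put $Q=P_i^n$, and now let $\Upsilon=U(\{t-s>\sigma_i\})$. As in (5),
$$d\mathbb P_n/dQ=(1-\Upsilon)/z,\qquad c_n=zZ_i^n,\qquad z=1-O(gL).\tag{12}$$

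Statement (b) follows from (11), (12) and Lemma 2(1, 2).

By (3), and (12) for lengths $n$ and $2n$,
$$c_{2n}/c_n^2=\theta_i(1+O(gL))=A^{-1}\Lambda^{-1/4}(1+O(\Lambda^{-\delta})).$$
The limit $\mu=\lim c_n^{1/n}$ exists by submultiplicativity. Telescoping gives
$$\log c_n-n\log\mu=-\sum_{r\ge0}2^{-r-1}\log\frac{c_{2^{r+1}n}}{c_{2^rn}^2}=\log A+\tfrac14\log\Lambda+O(\Lambda^{-\delta}).$$
This is (a).

By (12), it suffices to prove (c) under $Q$. Round the times to block endpoints and drop one block between consecutive increments. Lemmas 1 and 2(3) then give convergence of the finite-dimensional distributions. For intervals $J$ made of blocks, Lemma 2(1) gives
$$Q(\rho_J>y\sqrt{\tau_n})\lesssim(|J|/n)^{p/2}y^{-p}.$$
This gives tightness.

For the moments, fix $q\ge p$. Let $m_j<\infty$ be the maximum of $\|\rho_{(0,n]}\|_q/R_j$ over scale-$j$ chains with $\ell_j\le n\le4\ell_j$. For the pairs $i,j$ used in the induction, the proof of Lemma 2(1) gives
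$$m_j\le C_q\big(1+(\sigma_j/\ell_i)^{-1/4}m_i\big).$$
Since $\sigma_j/\ell_i\to\infty$, the sequence $m_j$ is bounded. The same estimate then bounds $S_n/\sqrt{\tau_n}$ in $L^q$, so all moments converge.

For real times in (D), use legs of duration $r\in[1,2]$. All estimates are uniform in $r$. The constants $A(r)$ and $D_*(r)/r$ are uniform limits of continuous functions of $r$, and they agree at rationally related values of $r$. They are therefore constant. For real $n$, take $r=n/\lfloor n\rfloor$. ∎

## 6. Proof of (d) and (e)

Keep $\Lambda,L,Q,\Upsilon$ as in (12), and put $\sigma=\sigma_i$. In this section $p_n$ is the density with respect to $dx$ on the coset of $\Gamma$ containing $S_n$. In (A) this is twice the point probability. Constants may depend on the model.

**Cutting a walk.** Suppose $n=n_1+n_2$, and that $n_1,n_2$ and the memory $\sigma'\le\infty$ are all at least $n\Lambda^{-1/2}$. Then the chains with memory $\sigma'$ satisfy
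$$P^n\lesssim\Lambda^{1/4}\,P^{n_1}\otimes P^{n_2}.\tag{13}$$
To see this, choose a scale with block length in $(n\Lambda^{-1/2}/2,n\Lambda^{-1/2}]$. By Lemma 5(1), the three partition functions agree with those at that scale up to factors $1+O(\Lambda^{-1/2})$. So (3) and (11) give $Z^n/(Z^{n_1}Z^{n_2})\asymp\Lambda^{-1/4}$. Now drop the junction weight.

**Crude pointwise bounds.** By Lemma 3 and (12), the law of $S_n$ is the sum of a measure of density $O(\tau_n^{-2})$ and a measure of mass $O(\Lambda^{-10})$. Let $s_n=\tau_n^2\|p_n\|_\infty$, which is finite. Cutting in the middle gives $s_n\lesssim\Lambda^{1/4}(1+\Lambda^{-10}s_{\lceil n/2\rceil})$. By induction, $s_n\lesssim\Lambda^{1/4}$.

If $S_n=x$, then one half of the walk has displacement at least $|x|/2$. Cutting again and using the $p$-th moment gives
$$\|p_n\|_\infty\lesssim\Lambda^{1/4}\tau_n^{-2},\qquad p_n(x)\lesssim\Lambda^{1/2}\tau_n^{-2}(\tau_n/|x|^2)^{p/2}.\tag{14}$$

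**Weighted densities.** For a path function $H\in[0,1]$, let $q_H$ be the density of $E_Q[H;S_n\in dx]$. In (C), $q_H$ is continuous when $H$ is, since the path is a Brownian bridge plus a linear drift. Almost-everywhere bounds on such densities therefore hold everywhere.

A chain of length $\sigma$ has the full interaction, and $\tau_\sigma\asymp\tau_n/L$. If $H$ does not depend on the tail, cut off the tail using (13), and apply (14) to it. This gives
$$q_H\lesssim\Lambda^{1/2}L^2\tau_n^{-2}\,E_i^{n-\sigma}H.\tag{15}$$
The same bound holds if $H$ does not depend on the head.

Suppose instead that $H$ depends only on the head and tail, and that $E_QH\ge1/\Lambda$. We claim that
$$q_H(x)=\big(\varphi_{\tau_n}(x)+O(\Lambda^{-\delta}\tau_n^{-2})\big)E_QH.\tag{16}$$

Write $Q=\theta'^{-1}w\,(P_i^{n-\sigma}\otimes\mathbb P_\sigma)$, where $\theta'\asymp\Lambda^{-1/4}$. Let $J$ consist of the interior blocks of the first factor, and put $Y=S_n-X_J$. None of $w,H,Y$ depends on the legs in $J$. For an arbitrary probability density $\psi$ on the coset, apply Lemma 3 to
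$$f(\eta,y)=\mathbb E_\sigma[wH\psi(y+Y)]\le\|p_\sigma\|_\infty.$$
This gives
$$q_H(x)=E_Q\big[H\varphi_{D_i|J|}(x-Y)\big]+O\big((L^{-1/10}E_QH+\Lambda^{-9})\tau_n^{-2}\big).$$
By Hölder's inequality, $E_Q[H|Y|]\lesssim\Lambda^{1/p}\sqrt{\tau_n/L}\,E_QH$. Also $D_i|J|=\tau_n(1+O(\Lambda^{-\delta}))$. This proves (16). Taking $H=1$ and using (12), we get $p_n\lesssim\tau_n^{-2}$.

Let $\Upsilon_0=U(\text{head}\times\text{tail})$. Every other pair avoids the head or avoids the tail. By (15) and Lemma 5(1), $q_{\Upsilon-\Upsilon_0}\lesssim\Lambda^{1/2}L^3g\,\tau_n^{-2}$. Therefore
$$p_n(x)=q_{1-\Upsilon_0}(x)+O(\Lambda^{-2/5}\tau_n^{-2}).\tag{17}$$

**Proof of (d).** If $S_n=x$ and $\Upsilon_0>0$, then the head or the tail has radius at least $|x|/3$. Apply (15) to these two events, using their $p$-th moments. With (16) and (17), this gives
$$p_n(x)=\varphi_{\tau_n}(x)+O(\Lambda^{-\delta}\tau_n^{-2})\qquad\text{for }|x|\ge\Lambda^{-\delta}\sqrt{\tau_n}.\tag{18}$$

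By (a), $\mu^{-n}c_n\sim(A/D_*)(\tau_{n+1}-\tau_n)$. Put $y=(\log|x|)^{\delta/4}$ and split the sum in (d) into three ranges.

* For $\tau_n<|x|^2/y$, (14) bounds the contribution by $C|x|^{-2}(\log|x|)^{1/2}y^{1-p/2}=o(|x|^{-2})$. Any fixed $n$ contributes less than every power of $1/|x|$.
* For $\tau_n>y|x|^2$, the bound $p_n\lesssim\tau_n^{-2}$ gives $O(|x|^{-2}/y)$.
* In the remaining range, (18) gives $(1+o(1))(A/D_*)\int_0^\infty\varphi_t(x)\,dt$.

The integral equals $1/(2\pi^2|x|^2)$. In (A), only every second $n$ contributes, which cancels the factor $2$ between point probabilities and densities. This proves (d).

In (A) and (B) the first step is independent of the others. Inserting $H=1\{S_1=e\}$ for a fixed step $e$ therefore gives the same result for $S_n-S_1$.

**Proof of (e).** In (A)–(C) we have $u(\xi,\xi';x)=u(\xi',\xi;-x)$. So on $\{S_n=0\}$, the weight $1-\Upsilon_0$ equals the full interaction weight $H_0$ between tail and head when the head is attached after the tail. The function $H_0$ depends only on those legs.

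By Lemma 1, $E_QH_0=(Q\otimes Q)H_0+O(\varepsilon_i)$, where on the right the tail and head come from independent chains. Comparing the factors present in each weight gives
$$\frac{c_{2n}}{(Z_i^n)^2}\le(Q\otimes Q)H_0\le\frac{Z_i^{2n}}{(Z_i^n)^2}.$$
Hence $E_QH_0\sim\theta_i\asymp\Lambda^{-1/4}$, which dominates the factor $\Lambda^{-2/5}$ in (17). By (16) and (17), $p_n(0)\sim\theta_i(2\pi\tau_n)^{-2}$. Since $\theta_ic_n\sim\mu^n$, this proves (e). ∎
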